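\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\title{Hypergraph Bisection, Spiked Tensor Models, and the Size of Semidefinite Relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact recovery in the spiked tensor model and in the Gaussian planted bisection model, which arises from community detection in hypergraphs. For spiked 4-tensors in dimension $n$, Kim, Bandeira and Goemans showed that the degree 4 Sum-of-Squares relaxation of maximum likelihood has its threshold at noise level $\sigma\approx n$, up to polylogarithmic factors. We prove that, in both models, \emph{every} semidefinite relaxation of size $S\ge n$ fails once $\sigma\ge Cn\sqrt{\log S}$. We also prove that the degree $d$ Sum-of-Squares relaxation is exact when $\sigma\le c\min\{n\sqrt d,\,n^{3/2}/\sqrt{\log n}\}$. This locates the threshold of every level of the hierarchy within a factor $O(\sqrt{\log(en/d)})$, and within a constant factor when $d=4$ or $d\ge n/\log n$. Earlier lower bounds for growing degree lost a power of $n$ and applied only to Sum-of-Squares. Our lower bound extends to spiked tensors of every order $k\geq 3$. It rests on a two-point inequality for the distance to the positive semidefinite cone.
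\end{abstract}

\section{Introduction}

Semidefinite programming works remarkably well for community detection in graphs. In the stochastic block model with two equal communities, the basic semidefinite relaxation of the maximum-likelihood estimator (MLE) finds the hidden partition all the way to the information-theoretic threshold \cite{ABH,HWX,Ban}.

For hypergraphs the likelihood is a polynomial of higher degree, and there are many ways to relax it. Kim, Bandeira and Goemans \cite{KBG} studied this problem through a Gaussian analogue of the hypergraph block model, which they compared with the spiked tensor model of Montanari and Richard \cite{MR}; see also \cite{Kim}. They analyzed one relaxation in each model, and left higher levels of the Sum-of-Squares (SoS) hierarchy for future work. Here we determine, up to a logarithmic factor in the exponent, how large a semidefinite relaxation of the MLE must be to tolerate a given amount of noise.

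We state the results for tensors of order $k=4$. The appendices prove them for general $k$. The letters $c$ and $C$ denote positive constants that depend only on $k$, and ``with high probability'' means with probability $1-o_n(1)$.

\subsection{The two Gaussian models}

Let $n$ be even and let $\Omega=\{x\in\{\pm1\}^n:\one^Tx=0\}$. For a hidden $y\in\Omega$ we observe
\[
\bT=s(y)+\sigma\bW,
\]
where $\bW$ is a $k$-tensor with i.i.d.\ standard Gaussian entries. In the \emph{spiked tensor model}, $s(x)=x^{\otimes k}$. In the \emph{planted bisection model},
\[
s(x)=\Big(\frac{\one+x}{2}\Big)^{\otimes k}+\Big(\frac{\one-x}{2}\Big)^{\otimes k},
\]
which is the indicator of the $k$-tuples lying inside one community. In both models the MLE maximizes $\ip{\bT,s(x)}$ over $x\in\Omega$.

For $k=4$, the results of \cite{KBG} are as follows. In both models the MLE has its threshold at a constant multiple of $n^{3/2}/\sqrt{\log n}$. In the bisection model, a noise level of that order can be handled efficiently by discarding the quartic part of the likelihood and relaxing what remains. In the spiked model, the degree 4 SoS relaxation of the MLE succeeds for $\sigma\lesssim n/\sqrt{\log n}$ and fails for $\sigma\ge n(\log n)^{1/2+\epsilon}$ \cite[Theorem 4 and its proof]{KBG}. It is this last theorem that we strengthen.

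\subsection{Earlier work on higher degrees}

Spectral and SoS algorithms running in time $n^{O(d)}$ handle spiked 4-tensors at noise level $n\sqrt d$, up to logarithmic factors \cite{BGL,RRS,WEM,Has}. Kothari and Xu \cite{KX} removed the logarithm for $d\le n^{\delta}$, where $\delta>0$ is a constant. Schmidhuber and Hastings \cite{SH} did so for the related $k$XOR problem, over a wider range of $d$. The low-degree likelihood ratio predicts that this trade-off is optimal \cite{KWB}.

The known lower bounds for relaxations are weaker. Those of \cite{HSS,BGL,KBG} concern the lowest degree that can express the objective. For growing degree, the best bound we know of was stated by Hopkins et al.\ \cite{HKPRSS} and proved in detail by Potechin and Rajendran \cite{PR}, for the spherical problem. In our normalization it says that for some constant $c$ and all small $\epsilon>0$, degree $n^{c\epsilon}$ SoS cannot certify $\ip{\bW,x^{\otimes4}}\le n^{3-\epsilon}$.

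Theorem \ref{thm:A} below gives this conclusion up to degree $cn^{2\epsilon}/\log n$, for all $0<\epsilon<1/2$. The exponent $2\epsilon$ is optimal. The theorem also applies to all other semidefinite relaxations of the same size.

\section{Semidefinite relaxations of the likelihood}

A \emph{semidefinite relaxation of size $S$} is a set
\[
\cK=\{\pi(X):X\in\cL,\ X\succeq0\}
\]
that contains $s(x)$ for every $x\in\Omega$. Here $\cL$ is an affine space of real symmetric $S\times S$ matrices and $\pi$ is an affine map. This is the usual notion of an extended formulation \cite{LRS}. The set $\cK$ may not depend on $\bW$, but it need not be symmetric or efficiently constructible. Relaxations of the problem on the whole hypercube, or on the sphere of radius $\sqrt n$, are included.

Let $\val_\cK(\bT)=\sup_{Z\in\cK}\ip{\bT,Z}$. We say that $\cK$ \emph{recovers} $y$ if $s(y)$ is the unique maximizer, and that $\cK$ \emph{fails} if $s(y)$ is not a maximizer.

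\begin{theorem}\label{thm:A}
In either model with $k=4$, let $\cK$ be a semidefinite relaxation of size $S$, where $n\le S\le2^n$. With probability at least $1-e^{-cn}$ for large $n$,
\[
\val_\cK(\bW)\ge\frac{c\,n^3}{\sqrt{\log S}},
\]
and $\cK$ fails for every $\sigma\ge Cn\sqrt{\log S}$.
\end{theorem}

The range of $S$ is no real restriction. A smaller relaxation can be padded to size $n$, and every relaxation contains the convex hull of $s(\Omega)$, which has size at most $2^n$. In particular, the failure result of \cite{KBG} holds for every relaxation of polynomial size, and without the $\epsilon$.

We sketch the proof and give the details in Appendix \ref{app:A}. Let $Q(x)$ be a feasible matrix representing $x$, and let $w$ be the vector of signs of $\bW$. We average $Q(x)$ against the likelihood ratio of a planted model, truncated to degree $O(\log S)$ in $w$. This is the pseudo-calibration of Barak et al.\ \cite{BHKKMP}, which was applied to general linear programs in \cite{BR}. It produces a matrix $M(w)$ that has a large objective value and, after scaling, satisfies the linear constraints. The difficulty is positivity.

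The main step is an inequality for the negative part $X_-$ of a symmetric matrix $X$. For symmetric $A,B$ and $0<\theta\le1$,
\begin{equation}\label{eq:twopoint}
\frac12\sum_{\pm}\Big\|\Big(A\pm\frac\theta2B\Big)_-\Big\|_F^2\le
\left\|\begin{pmatrix}A&\theta B\\ \theta B&\theta^2A\end{pmatrix}_-\right\|_F^2 .
\end{equation}
Applying it once for each entry of $w$ bounds $\EE\|M(w)_-\|_F^2$ in terms of a single deterministic matrix. That matrix is a true moment matrix plus a small tail, which we control by a second moment computation.

The idea of exploiting square roots of noisy positive semidefinite matrix functions appears in recent work of Kothari and Lin \cite{KL}. Building on \cite{LRS}, they prove nearly exponential worst-case lower bounds for constraint satisfaction problems. Their factorization lemma \cite[Lemma 3.3]{KL} is proved by a recursive decomposition and carries a logarithmic loss. Inequality \eqref{eq:twopoint} instead tensorizes exactly, in the manner of matrix-valued hypercontractivity \cite{BRW}, and costs only a constant factor in our setting.

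\section{Sum-of-Squares relaxations}

Let $d$ be even. A \emph{pseudo-expectation of degree $d$} is a linear functional $\pE$ on the functions $\{\pm1\}^n\to\RR$ of degree at most $d$, such that $\pE[1]=1$ and $\pE[q^2]\ge0$ whenever $\deg q\le d/2$. It is \emph{balanced} if $\pE[(\one^Tx)q]=0$ whenever $\deg q<d$. For $d\ge k$, the degree $d$ SoS relaxation is
\[
\cK_d=\{\pE[s(x)]:\pE\text{ is a balanced pseudo-expectation of degree }d\}.
\]
The moment matrix of $\pE$ exhibits $\cK_d$ as a semidefinite relaxation of size $\binom{n}{\le d/2}$.

\subsection{Exact recovery at every degree}

\begin{theorem}\label{thm:B}
In either model with $k=4$, let $4\le d\le n$. If
\[
\sigma\le c\min\Big\{n\sqrt d,\ \frac{n^{3/2}}{\sqrt{\log n}}\Big\},
\]
then $\cK_d$ recovers $y$ with high probability.
\end{theorem}

The scale $n\sqrt d$ is that of \cite{WEM,KX}. Theorem \ref{thm:B} shows that the relaxation of the MLE is itself exact at this scale, with no rounding, and that this continues up to the order of the statistical threshold.

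To prove it, we write $x=my+v$ with $v\perp y$ and bound each noise term by a multiple of $\|v\|^2$. The main terms are quadratic in $v$. We lift their remaining factors of $x$ to a symmetric tensor power, as in \cite{WEM,Has}, but leave the two factors of $v$ in place. The resulting random matrix is then covered by an inequality of Haagerup and Thorbj{\o}rnsen, with no logarithmic loss. See Appendix \ref{app:B}.

\subsection{Failure at every degree}

\begin{theorem}\label{thm:C}
In either model with $k=4$, let $4\le d\le n$. If
\[
\sigma\ge C\min\Big\{n\sqrt{d\log(en/d)},\ \frac{n^{3/2}}{\sqrt{\log n}}\Big\},
\]
then $\cK_d$ fails with high probability. For $d=4$, it is enough that $\sigma\ge Cn$.
\end{theorem}

The first term of the minimum comes from Theorem \ref{thm:A}, and the second from the failure of the MLE. The statement for $d=4$ has a short direct proof. See Appendix \ref{app:C}.

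\subsection{Comparison of the thresholds}

We collect the consequences for $k=4$. They hold in both models.
\begin{itemize}
\item The threshold of $\cK_4$ is $\Theta(n)$. For $d\ge n/\log n$, the threshold of $\cK_d$ is $\Theta(n^{3/2}/\sqrt{\log n})$. In between, it lies between $cn\sqrt d$ and $Cn\sqrt{d\log(en/d)}$.
\item Let $\sigma=n^{1+\epsilon}$ with $0<\epsilon<1/2$. The least size $S$ of a relaxation that recovers $y$ with high probability satisfies
\[
cn^{2\epsilon}\le\log S\le Cn^{2\epsilon}\log n .
\]
\item If $\sigma$ is a small constant multiple of the statistical threshold, then $\log S$ is at least of order $n/\log n$ and at most of order $n\log\log n/\log n$.
\end{itemize}

Relaxations of the full likelihood therefore behave alike in the two models, although the bisection model is computationally easy. The truncation of the objective in \cite{KBG} cannot be replaced by a better choice of feasible region: with the full objective, size $\exp(\Omega(n/\log n))$ is needed to reach the same order of $\sigma$. This also marks the scope of Theorem \ref{thm:A}. It limits the value and the exactness of relaxations, and does not rule out other algorithms.

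We expect the threshold of $\cK_d$ to be $\Theta(n\sqrt d)$ for all $d\le n/\log n$, but we have not been able to remove the factor $\sqrt{\log(en/d)}$. It arises because Theorem \ref{thm:A} uses only the size of the relaxation. A similar logarithm remains in the SoS lower bounds for random $k$XOR \cite{KMOW,SH}.

\appendix

\section{Proof of Theorem \ref{thm:A}}\label{app:A}

\begin{theorem}[Theorem \ref{thm:A}, general $k$]\label{thm:A2}
Consider the spiked model with $k\ge3$, or the bisection model with even $k\ge4$. Let $\cK$ be a semidefinite relaxation of size $S$, where $n\le S\le2^n$. With probability at least $1-e^{-cn}$ for large $n$,
\[
\val_\cK(\bW)\ge c\,n^{3k/4}(\log S)^{-(k-2)/4},
\]
and $\cK$ fails for every $\sigma\ge Cn^{k/4}(\log S)^{(k-2)/4}$.
\end{theorem}

\subsection{Notation}

For a real symmetric matrix $X$ we write $X=X_+-X_-$, where $X_\pm\succeq0$ and $X_+X_-=0$. The Frobenius distance from $X$ to the positive semidefinite cone is $\|X_-\|_F$. For $w\in\{\pm1\}^N$ and $\gamma\subseteq[N]$, let $w_\gamma=\prod_{e\in\gamma}w_e$. We write $\alpha\oplus\beta$ for the symmetric difference of two sets.

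We use the standard concentration bounds for a $\rho$-Lipschitz function of a standard Gaussian vector. Its variance is at most $\rho^2$, and each of its tails at distance $t$ from the mean has probability at most $e^{-t^2/2\rho^2}$.

\subsection{The two-point inequality}

\begin{lemma}\label{lem:two}
Inequality \eqref{eq:twopoint} holds for all real symmetric matrices $A,B$ of the same size and all $0<\theta\le1$.
\end{lemma}

\begin{proof}
Let $\epsilon=\theta/2$. Denote the left-hand side of \eqref{eq:twopoint} by $\Phi$, and the block matrix on the right by $H$. Define symmetric matrices $P,D$ by
\[
P\pm D=(A\pm\epsilon B)_- .
\]
Since $\ip{X_-,X}=-\|X_-\|_F^2$, we have
\begin{equation}\label{eq:Phi}
\Phi=\|P\|_F^2+\|D\|_F^2=-\ip{P,A}-\epsilon\ip{D,B}.
\end{equation}

The matrices $P\pm\epsilon D=\frac{1\pm\epsilon}2(P+D)+\frac{1\mp\epsilon}2(P-D)$ are positive semidefinite, and each is at most $\frac{1+\epsilon}{1-\epsilon}$ times the other. Define symmetric matrices $a,b$ by $a\pm b=(P\pm\epsilon D)^{1/2}$. Then $a\succeq0$ and
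\[
a^2+b^2=P,\qquad ab+ba=\epsilon D.
\]
The square root is operator monotone, so
\[
a\pm b\preceq\Big(\frac{1+\epsilon}{1-\epsilon}\Big)^{1/2}(a\mp b)\preceq\frac{1+\epsilon}{1-\epsilon}\,(a\mp b).
\]
This rearranges to $\pm b\preceq\epsilon a$. In an orthonormal eigenbasis of $b$ we get $b_{ii}^2\le\epsilon^2a_{ii}^2\le\epsilon^2(a^2)_{ii}$, and hence
\begin{equation}\label{eq:b4}
\tr b^4\le\epsilon^2\tr(a^2b^2).
\end{equation}
Also $\tr(abab)=\|a^{1/2}ba^{1/2}\|_F^2\ge0$, so
\begin{equation}\label{eq:a2b2}
\epsilon^2\|D\|_F^2=2\tr(a^2b^2)+2\tr(abab)\ge2\tr(a^2b^2).
\end{equation}

Now consider the positive semidefinite matrix
\[
\widehat P=\begin{pmatrix}a\\ b/\theta\end{pmatrix}\begin{pmatrix}a\\ b/\theta\end{pmatrix}^T
=\begin{pmatrix}a^2&ab/\theta\\ ba/\theta&b^2/\theta^2\end{pmatrix}.
\]
By \eqref{eq:Phi}, $\langle\widehat P,H\rangle=\ip{a^2+b^2,A}+\ip{ab+ba,B}=-\Phi$. By \eqref{eq:b4}, \eqref{eq:a2b2} and $\tr a^4\le\|P\|_F^2$,
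\[
\|\widehat P\|_F^2=\tr a^4+\frac{2\tr(a^2b^2)}{\theta^2}+\frac{\tr b^4}{\theta^4}
\le\|P\|_F^2+\Big(\frac14+\frac1{32}\Big)\|D\|_F^2\le\Phi .
\]
Therefore $\Phi=-\langle\widehat P,H\rangle\le\langle\widehat P,H_-\rangle\le\sqrt\Phi\,\|H_-\|_F$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $(M_\gamma)_{\gamma\subseteq[N]}$ be real symmetric matrices of the same size, and let $0<\theta\le1$. Define a matrix-valued function $M$ and a block matrix $H$ by
\[
M(w)=\sum_\gamma(\theta/2)^{|\gamma|}w_\gamma M_\gamma,\qquad
H_{\alpha,\beta}=\theta^{|\alpha|+|\beta|}M_{\alpha\oplus\beta}\quad(\alpha,\beta\subseteq[N]).
\]
For $w$ uniform on $\{\pm1\}^N$, we have $\EE\|M(w)_-\|_F^2\le\|H_-\|_F^2$.
\end{lemma}

\begin{proof}
For $0\le i\le N$, let $H^{(i)}$ be the symmetric matrix with blocks
\[
H^{(i)}_{\alpha,\beta}=\theta^{|\alpha|+|\beta|}\sum_{\gamma\subseteq[N]\setminus[i]}(\theta/2)^{|\gamma|}w_\gamma M_{(\alpha\oplus\beta)\cup\gamma}
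\qquad(\alpha,\beta\subseteq[i]).
\]
Then $H^{(0)}=M(w)$ and $H^{(N)}=H$. Write $H^{(i-1)}=A+\frac\theta2w_iB$, where $A$ and $B$ depend only on $w_{i+1},\dots,w_N$. Ordering the subsets of $[i]$ according to whether they contain $i$, we find
\[
H^{(i)}=\begin{pmatrix}A&\theta B\\ \theta B&\theta^2A\end{pmatrix}.
\]
By Lemma \ref{lem:two}, $\EE\|H^{(i)}_-\|_F^2$ is nondecreasing in $i$.
\end{proof}

\subsection{Constructing feasible points}

The next proposition uses no tensor structure. In it, $\Omega$ may be any finite set.

\begin{proposition}\label{prop:general}
Let $s:\Omega\to[-1,1]^N$, and let $\cK\subseteq[-1,1]^N$ be a semidefinite relaxation of size $S$ that contains $s(\Omega)$. Let $u:\Omega\to\{\pm1\}^N$, and let $x,x'$ be independent samples from a distribution on $\Omega$. Suppose that an integer $R$ and a number $\theta>0$ satisfy
\begin{equation}\label{eq:hyp}
2^R\ge15S^2,\qquad\theta^4N\le1,\qquad
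\sum_{r=0}^{2R}\frac{(4\theta^2)^r}{r!}\,\EE\,|\ip{u(x),u(x')}|^r\le2 .
\end{equation}
Then a standard Gaussian vector $\bW\in\RR^N$ satisfies
\[
\EE\val_\cK(\bW)\ge\frac\theta{13}\,\EE\ip{u(x),s(x)}-2\sqrt N .
\]
\end{proposition}

\begin{proof}
\emph{Normalization.} We begin with a rescaling of the kind used in \cite{BDP}. For each $x\in\Omega$ choose $Q(x)\in\cL$ with $Q(x)\succeq0$ and $\pi(Q(x))=s(x)$. Regard these matrices as operators on the sum $V$ of their ranges. Let $\overline Q$ maximize the determinant over their convex hull. It is positive definite on $V$, because the average of all the $Q(x)$ is.

Differentiating $\log\det((1-t)\overline Q+tQ(x))$ at $t=0$ gives $\tr(\overline Q^{-1}Q(x))\le\dim V\le S$. Thus
\[
Q'(x)=\overline Q^{-1/2}Q(x)\overline Q^{-1/2}
\]
is positive semidefinite and has $\|Q'(x)\|_F\le S$.

\medskip\noindent\emph{The candidate.} For $w\in\{\pm1\}^N$ let
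\[
g(x,w)=\sum_{|\gamma|\le2R}(\theta/2)^{|\gamma|}u(x)_\gamma w_\gamma,
\]
and put $M(w)=\EE_x[g(x,w)Q'(x)]$ and $z(w)=\EE_x[g(x,w)]$. Then $M$ has the form in Lemma \ref{lem:tensor}, with $M_\gamma=\EE_x[u(x)_\gamma Q'(x)]$ for $|\gamma|\le2R$ and $M_\gamma=0$ otherwise.

Passing from sets to ordered tuples, and allowing repeated entries, gives
\begin{align*}
r!\sum_{|\gamma|=r}\|M_\gamma\|_F^2
&\le\sum_{e_1,\dots,e_r\in[N]}\big\|\EE_x[u(x)_{e_1}\cdots u(x)_{e_r}Q'(x)]\big\|_F^2\\
&=\EE\big[\ip{u(x),u(x')}^r\ip{Q'(x),Q'(x')}\big]\\
&\le S^2\,\EE\,|\ip{u(x),u(x')}|^r .
\end{align*}
By \eqref{eq:hyp}, it follows that
\begin{equation}\label{eq:coeff}
\sum_\gamma(4\theta^2)^{|\gamma|}\|M_\gamma\|_F^2\le2S^2 .
\end{equation}
The same computation with the scalar $1$ in place of $Q'(x)$, together with Parseval's identity, gives $\EE\,z(w)^2\le2$.

\medskip\noindent\emph{Approximate positivity.} Let $H$ be as in Lemma \ref{lem:tensor}. Obtain $H'$ from $H$ by keeping the blocks with $|\alpha|,|\beta|\le R$ and setting the others to zero. Then
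\[
H'=\EE_x\big[\phi(x)\phi(x)^T\otimes Q'(x)\big]\succeq0,
\]
where the coordinate of $\phi(x)$ indexed by $\alpha$ is $\theta^{|\alpha|}u(x)_\alpha$ if $|\alpha|\le R$, and zero otherwise.

Every discarded block has $|\alpha\cup\beta|>R$. Given disjoint sets $\gamma$ and $\delta$, there are $2^{|\gamma|}$ pairs $(\alpha,\beta)$ with $\alpha\oplus\beta=\gamma$ and $\alpha\cap\beta=\delta$. Each such pair has $|\alpha|+|\beta|=|\gamma|+2|\delta|$ and $|\alpha\cup\beta|=|\gamma|+|\delta|$. Hence, by Lemma \ref{lem:tensor}, \eqref{eq:coeff} and \eqref{eq:hyp},
\begin{align*}
\EE\|M(w)_-\|_F^2\le\|H-H'\|_F^2
&\le2^{-R}\sum_{\alpha,\beta}2^{|\alpha\cup\beta|}\theta^{2|\alpha|+2|\beta|}\|M_{\alpha\oplus\beta}\|_F^2\\
&\le2^{-R}(1+2\theta^4)^N\sum_\gamma(4\theta^2)^{|\gamma|}\|M_\gamma\|_F^2\\
&\le2^{-R}\cdot2e^2S^2\le1 .
\end{align*}

\medskip\noindent\emph{Correction.} Let
\[
\eta(w)=\|M(w)_-\|_F+|z(w)|+1,\qquad\tau(w)=z(w)+\eta(w)\ge1 .
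\]
The estimates above give $(\EE\eta^2)^{1/2}\le4$ and $(\EE\tau^2)^{1/2}\le5$. Define
\[
X(w)=\frac{\EE_x[g(x,w)Q(x)]+\eta(w)\overline Q}{\tau(w)} .
\]
This is an affine combination of the matrices $Q(x)$, so it lies in $\cL$. Its numerator vanishes on $V^\perp$, and on $V$ it equals
\[
\overline Q^{1/2}\big(M(w)+\eta(w)I\big)\overline Q^{1/2}\succeq0 .
\]
Thus $\pi(X(w))\in\cK$ for every $w$. Since $\pi$ is affine,
\[
\tau(w)\,\pi(X(w))=\EE_x[g(x,w)s(x)]+\eta(w)\overline s,
\qquad\text{where }\overline s=\pi(\overline Q)\in\cK .
\]

\medskip\noindent\emph{The objective value.} Let $w$ be the vector of signs of $\bW$, so that $\EE[\bW\mid w]=\sqrt{2/\pi}\,w$. Write $\kappa=\EE\ip{u(x),s(x)}$. We have $\EE_w[g(x,w)w]=\frac\theta2u(x)$ and $\EE\ip{w,\overline s}^2\le N$. Therefore
\[
\EE[\tau(w)\val_\cK(\bW)]\ge\EE\ip{\bW,\tau(w)\pi(X(w))}\ge\sqrt{\frac2\pi}\Big(\frac{\theta\kappa}2-4\sqrt N\Big).
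\]

The function $\val_\cK$ is $\sqrt N$-Lipschitz, and its mean is at least $\EE\ip{\bW,\overline s}=0$. By Cauchy--Schwarz, the left-hand side above is at most $5(\EE\val_\cK(\bW)+\sqrt N)$. Since $\sqrt{2/\pi}/10>1/13$, this proves the proposition when $\kappa\ge0$. When $\kappa<0$ it follows from $\EE\val_\cK(\bW)\ge0$.
\end{proof}

\subsection{Application to the two models}

\begin{proof}[Proof of Theorem \ref{thm:A2}]
Let $N=n^k$ and $\cK'=\cK\cap[-1,1]^N$. Appending a diagonal block with entries $1\pm\pi(X)_e$ shows that $\cK'$ is a semidefinite relaxation of size $S'=S+2N\le3S^k$. Put
\[
R=\lceil\log_2(15S'^2)\rceil,\qquad\theta^{-2}=8e(2kn)^{k/2}(2R)^{k/2-1}.
\]
Then $R=\Theta(\log S)$ and $\theta^4N\le1$.

Take $u(x)=x^{\otimes k}$ and $x=(\zeta,-\zeta)$, with $\zeta$ uniform on $\{\pm1\}^{n/2}$. Checking the last condition of \eqref{eq:hyp} is the usual low-degree computation \cite{KWB}. Khintchine's inequality gives $\EE|x^Tx'|^p\le(2pn)^{p/2}$. Using $r!\ge(r/e)^r$, we get for $1\le r\le2R$
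\[
\frac{(4\theta^2)^r}{r!}\,\EE|x^Tx'|^{kr}\le\Big(4e\theta^2(2kn)^{k/2}r^{k/2-1}\Big)^r\le2^{-r}.
\]
So Proposition \ref{prop:general} applies to $\cK'$.

The inner product $\ip{u(x),s(x)}$ equals $N$ in the spiked model, and $2^{1-k}N$ in the bisection model with $k$ even. Since $S\le2^n$, we also have $\theta^2N\ge cn$. Hence, for large $n$,
\[
\EE\val_{\cK'}(\bW)\ge3c_0\theta N
\]
with $c_0>0$ depending only on $k$. By Gaussian concentration, with probability at least $1-2e^{-c_0^2\theta^2N/2}$ we have both
\[
\val_{\cK'}(\bW)\ge2c_0\theta N\qquad\text{and}\qquad\ip{\bW,s(y)}\le c_0\theta N .
\]
The first inequality gives the claimed bound on $\val_\cK(\bW)$.

Finally, $|\ip{s(y),Z}|\le N$ for all $Z\in[-1,1]^N$. Therefore
\begin{equation}\label{eq:fail}
\val_{\cK'}(\bT)-\ip{\bT,s(y)}\ge\sigma\big(\val_{\cK'}(\bW)-\ip{\bW,s(y)}\big)-2N .
\end{equation}
The right-hand side is positive when $\sigma>2/(c_0\theta)$. In that case $\cK\supseteq\cK'$ fails.
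\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{app:B}

\begin{theorem}[Theorem \ref{thm:B}, general $k$]\label{thm:B2}
Let $k$ and $d$ be even, with $4\le k\le d\le n$. In either model, $\cK_d$ recovers $y$ with high probability if
\[
\sigma\le c\min\Big\{n^{k/4}d^{(k-2)/4},\ \frac{n^{(k-1)/2}}{\sqrt{\log n}}\Big\}.
\]
\end{theorem}

Throughout this appendix, $j$ is an even integer with $2\le j\le k$, and $\bG$ is a $j$-tensor with i.i.d.\ standard Gaussian entries. Identities in $x$ are identities of functions on $\{\pm1\}^n$.

\subsection{A matrix-valued certificate}

We use the following inequality. It is stated in \cite[Section 4]{Pis} for complex Gaussian matrices, and the real case follows by taking real parts.

\begin{theorem}[\cite{HT,Pis}]\label{thm:HT}
Let $G_i$ be independent $n\times n$ matrices with i.i.d.\ standard Gaussian entries, and let $Y_i$ be real $D\times D$ matrices. For an absolute constant $C$,
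\[
\EE\Big\|\sum_iG_i\otimes Y_i\Big\|\le C\sqrt{n+\log D}\,
\max\Big\{\Big\|\sum_iY_iY_i^T\Big\|,\Big\|\sum_iY_i^TY_i\Big\|\Big\}^{1/2}.
\]
\end{theorem}

\begin{lemma}\label{lem:cert}
Let $\Pi$ be a fixed orthogonal projection on the space of $j$-tensors. With high probability, every pseudo-expectation of degree $d$ and every vector $v=(v_1,\dots,v_n)$ of linear forms in $x$ satisfy
\[
\pE\ip{\Pi\bG,\,v\otimes v\otimes x^{\otimes(j-2)}}\le Cn^{3j/4-1}d^{-(j-2)/4}\,\pE\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Let $r=j/2-1$ and $\ell=d/2-1\ge r$. Write $(\ell)_r=\ell!/(\ell-r)!$, and note that $(\ell)_r\ge cd^r$.

Let $\cH_t$ be the space of homogeneous polynomials of degree $t$ in auxiliary variables $\xi_1,\dots,\xi_n$. Give it the inner product in which the monomials $\xi^\nu/\sqrt{\nu!}$ are orthonormal. Multiplication by $\xi_i$ is then adjoint to $\partial_i$. On $\cH_t$ we have $\sum_i\xi_i\partial_i=t$ and $\sum_i\partial_i\xi_i=n+t$.

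For tuples $I,J\in[n]^r$, let $Y_{IJ}=\xi_I\partial_J$ act on $\cH_\ell$, where $\xi_I$ and $\partial_J$ are the products over the entries of the tuples. Then $Y_{IJ}^T=Y_{JI}$, and
\[
\sum_{I,J}Y_{IJ}^TY_{IJ}=\sum_{I,J}Y_{IJ}Y_{IJ}^T=\rho^2\,\mathrm{Id},\qquad
\rho^2=(\ell)_r\prod_{i=1}^r(n+\ell-i)\le(\ell)_r(2n)^r .
\]

For a $j$-tensor $\bF$, let $F_{IJ}$ be the $n\times n$ matrix obtained by fixing the last $2r$ indices to $(I,J)$. Set
\[
K(\bF)=\sum_{I,J}F_{IJ}\otimes Y_{IJ}.
\]
Since $\dim\cH_\ell\le4^n$, Theorem \ref{thm:HT} gives $\EE\|K(\bG)\|\le C\rho\sqrt n$. The tensors $\Pi\bG$ and $\bG-\Pi\bG$ are independent and centered, so Jensen's inequality gives the same bound for $\EE\|K(\Pi\bG)\|$. Moreover,
\[
\|K(\bF)\|\le\Big\|\sum F_{IJ}F_{IJ}^T\Big\|^{1/2}\Big\|\sum Y_{IJ}^TY_{IJ}\Big\|^{1/2}\le\rho\|\bF\|_F .
\]
By Gaussian concentration, $\|K(\Pi\bG)\|\le C\rho\sqrt n$ with probability at least $1-e^{-n}$.

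Now let $\psi_x=(x^T\xi)^\ell/\sqrt{\ell!\,n^\ell}\in\cH_\ell$. We have $\|(x^T\xi)^t\|^2=t!\,n^t$ and $\partial_J(x^T\xi)^\ell=(\ell)_r\,x_J(x^T\xi)^{\ell-r}$. Hence $\|\psi_x\|^2=1$ and $\ip{\psi_x,Y_{IJ}\psi_x}=(\ell)_rn^{-r}x_Ix_J$. It follows that
\[
\ip{\bF,v\otimes v\otimes x^{\otimes2r}}=\frac{n^r}{(\ell)_r}\ip{v\otimes\psi_x,\ K(\bF)(v\otimes\psi_x)} .
\]

The coordinates of $v\otimes\psi_x$ have degree at most $d/2$ in $x$. So the matrix $\pE[(v\otimes\psi_x)(v\otimes\psi_x)^T]$ is positive semidefinite, with trace $\pE\|v\|^2$. The left-hand side in the lemma is therefore at most $\pE\|v\|^2$ times
\[
\frac{n^r}{(\ell)_r}\|K(\Pi\bG)\|\le Cn^{(3r+1)/2}d^{-r/2}=Cn^{3j/4-1}d^{-(j-2)/4}.\qedhere
\]
\end{proof}

In the spiked model, taking $v=x$ and $\Pi=\mathrm{Id}$ gives $\val_{\cK_d}(\bW)\le Cn^{3k/4}d^{-(k-2)/4}$ with high probability. For even $k$, this matches the value bound of Theorem \ref{thm:A2} with $d$ in place of $\log S$.

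\subsection{Expansion around the hidden vector}

Let $m=y^Tx/n$ and $v=x-my$. Then
\begin{equation}\label{eq:v}
\|v\|^2=n(1-m^2),\qquad2my_iv_i=1-m^2-v_i^2 .
\end{equation}
Given a pseudo-expectation of degree $d$, put $\Delta=\pE[1-m^2]$. Each function $m^{2i}(1-m^2)=\|m^iv\|^2/n$ is a sum of squares. The difference of two consecutive ones is the square $m^{2i}(1-m^2)^2$. Consequently,
\begin{equation}\label{eq:Delta}
0\le\pE[m^{j-2}(1-m^2)]\le\Delta,\qquad\Delta\le\pE[1-m^j]\le\frac j2\Delta .
\end{equation}

\begin{lemma}\label{lem:local}
With high probability, every pseudo-expectation of degree $d$ satisfies
\[
\pE\ip{\bG,x^{\otimes j}-y^{\otimes j}}\le C\Big(n^{3j/4}d^{-(j-2)/4}+n^{(j+1)/2}\sqrt{\log n}\Big)\Delta .
\]
\end{lemma}

\begin{proof}
Substitute $x=my+v$ in the factors of $x^{\otimes j}$ from left to right, stopping as soon as $v$ has appeared twice. This gives
\begin{align*}
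x^{\otimes j}-y^{\otimes j}={}&(m^j-1)y^{\otimes j}+m^{j-1}\sum_{a=1}^jy^{\otimes(a-1)}\otimes v\otimes y^{\otimes(j-a)}\\
&+\sum_{1\le a<b\le j}(my)^{\otimes(a-1)}\otimes v\otimes(my)^{\otimes(b-a-1)}\otimes v\otimes x^{\otimes(j-b)} .
\end{align*}
We pair each of the three parts with $\bG$.

With high probability $|\ip{\bG,y^{\otimes j}}|\le n^{(j+1)/2}$. By \eqref{eq:Delta}, the first part contributes at most $Cn^{(j+1)/2}\Delta$.

The second part gives $m^{j-1}\sum_ih_iy_iv_i$, where each $h_i$ is a centered Gaussian of variance at most $j^2n^{j-1}$. With high probability $\|h\|_\infty\le2j\sqrt{n^{j-1}\log n}$. By \eqref{eq:v},
\[
m^{j-1}\sum_ih_iy_iv_i=\frac12\sum_ih_i\big(m^{j-2}(1-m^2)-m^{j-2}v_i^2\big).
\]
Both functions in the parentheses have nonnegative pseudo-expectation, and each sums over $i$ to $nm^{j-2}(1-m^2)$. By \eqref{eq:Delta}, this part contributes at most $n\|h\|_\infty\Delta$.

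For the third part, note that $my=Px$, where $P=yy^T/n$ is an orthogonal projection. Fix $a<b$. Let $\bG'$ be the standard Gaussian tensor obtained from $\bG$ by moving modes $a$ and $b$ to the front. The term indexed by $(a,b)$ is then $\ip{\Pi\bG',v\otimes v\otimes x^{\otimes(j-2)}}$, where $\Pi$ applies $P$ to modes $3,\dots,b$. Lemma \ref{lem:cert} and $\pE\|v\|^2=n\Delta$ complete the proof.
\end{proof}

\subsection{Signal against noise}

\begin{proof}[Proof of Theorem \ref{thm:B2}]
Let $\pE$ be a balanced pseudo-expectation of degree $d$.

\medskip\noindent\emph{Signal.} In the spiked model, $\ip{s(y),s(x)}=n^km^k$. In the bisection model,
\begin{equation}\label{eq:signal}
\ip{s(y),s(x)}=2^{1-2k}n^k\big((1+m)^k+(1-m)^k\big)=4^{1-k}n^k\sum_{j\text{ even}}\binom kjm^j,
\end{equation}
up to a term $(\one^Tx)q$ with $\deg q<k$. By \eqref{eq:Delta}, in both models
\[
\pE\ip{s(y),s(y)-s(x)}\ge4^{1-k}n^k\Delta .
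\]

\medskip\noindent\emph{Noise.} We claim that with high probability every such $\pE$ satisfies
\[
\pE\ip{\bW,s(x)-s(y)}\le C\Big(n^{3k/4}d^{-(k-2)/4}+n^{(k+1)/2}\sqrt{\log n}\Big)\Delta .
\]
In the spiked model this is Lemma \ref{lem:local} with $j=k$. In the bisection model, expanding $s(x)$ gives
\[
\ip{\bW,s(x)}=2^{1-k}\sum_{U\subseteq[k],\ |U|\text{ even}}n^{(k-|U|)/2}\ip{\bG_U,x^{\otimes|U|}} .
\]
Here $\bG_U$ is the standard Gaussian $|U|$-tensor obtained by summing $\bW$ over the modes outside $U$ and normalizing. The term $U=\emptyset$ does not depend on $x$, and we apply Lemma \ref{lem:local} to the others. The claim follows because
\[
n^{(k-j)/2}\,n^{3j/4}d^{-(j-2)/4}=n^{k/2}d^{1/2}(n/d)^{j/4}
\]
is largest at $j=k$.

\medskip\noindent\emph{Uniqueness.} If the constant in the theorem is small enough, the two estimates give
\[
\ip{\bT,s(y)}-\pE\ip{\bT,s(x)}\ge4^{-k}n^k\Delta .
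\]
So $s(y)$ is a maximizer, and every maximizing $\pE$ has $\Delta=0$.

Write $\zeta_i=y_ix_i$. Since $\sum_{i,i'}(\zeta_i-\zeta_{i'})^2=2n^2(1-m^2)$, a maximizing $\pE$ has $\pE[(\zeta_i-\zeta_1)^2]=0$ for all $i$. Let $q$ and $q'$ be monomials of degrees at most $d/2-1$ and $d/2$. As $q^2=1$, Cauchy--Schwarz applied to $(\zeta_i-\zeta_1)q$ and $q'$ gives $\pE[(\zeta_i-\zeta_1)qq']=0$.

In a product of at most $k$ of the $\zeta_i$, we may therefore replace each factor by $\zeta_1$ without changing the pseudo-expectation. So every such product of even length has pseudo-expectation $1$. The entries of $s(x)$ are even polynomials of degree at most $k$, and hence $\pE[s(x)]=s(y)$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{app:C}

\begin{theorem}[Theorem \ref{thm:C}, general $k$]
Let $k$ and $d$ be even, with $4\le k\le d\le n$. In either model, $\cK_d$ fails with high probability under any one of the following conditions:
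\begin{itemize}
\item[(i)] $\sigma\ge Cn^{k/4}\big(d\log(en/d)\big)^{(k-2)/4}$;
\item[(ii)] $\sigma\ge Cn^{(k-1)/2}/\sqrt{\log n}$;
\item[(iii)] $d=k$ and $\sigma\ge Cn^{k/4}$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The size $S=\binom n{\le d/2}$ satisfies $n\le S\le2^n$ and
\[
\log S\le\frac d2\log(2en/d)\le d\log(en/d).
\]
Apply Theorem \ref{thm:A2}.

\medskip
(ii) In this range the MLE itself fails. Sharp constants for the MLE are given in \cite{KBG}, and the following argument suffices here. Match the $+1$ coordinates of $y$ with its $-1$ coordinates, and let $y^{(i)}\in\Omega$ be obtained by flipping the $i$th pair.

By \eqref{eq:signal} and its analogue for the spiked model, the tensors $s(y),s(y^{(1)}),\dots,s(y^{(n/2)})$ have equal norms and pairwise distances $\Theta(n^{(k-1)/2})$. Sudakov's minoration and Gaussian concentration give, with high probability,
\[
\max_i\ip{\bW,s(y^{(i)})-s(y)}\ge cn^{(k-1)/2}\sqrt{\log n}.
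\]
On the other hand, $\ip{s(y),s(y)-s(y^{(i)})}=\frac12\|s(y)-s(y^{(i)})\|_F^2=O(n^{k-1})$. So under (ii), some $s(y^{(i)})$ has a larger objective value than $s(y)$.

\medskip
(iii) Substitute $x=(\zeta,-\zeta)$ with $\zeta\in\{\pm1\}^{n/2}$. Any pseudo-expectation in $\zeta$ then gives a balanced one in $x$ of the same degree. Write
\[
\ip{\bW,s(x)}=\sum_{U\subseteq[n/2],\ |U|\le k}f_U\zeta_U .
\]
The coefficients $f_U$ with $|U|=k$ involve disjoint sets of entries of $\bW$. They are i.i.d.\ centered Gaussians whose variance is positive and independent of $n$. Let $\chi(U)$ be the sign of $f_U$.

Set $\pE[1]=1$ and $\pE[\zeta_U]=\lambda\chi(U)$ for $|U|=k$, and let all other moments be zero. The moment matrix is $I+\lambda B$. Here $B_{A,A'}=\chi(A\cup A')$ if $A$ and $A'$ are disjoint sets of size $k/2$, and all other entries of $B$ vanish.

For a unit vector $p$ indexed by the sets of size $k/2$,
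\[
p^TBp=\sum_{|U|=k}\chi(U)c_U,\qquad c_U=\sum_{A\subseteq U,\ |A|=k/2}p_A\,p_{U\setminus A}.
\]
By Cauchy--Schwarz, $\sum_Uc_U^2\le2^k$. Hoeffding's inequality then gives $\Pr(|p^TBp|>t)\le2\exp(-t^2/2^{k+1})$. A union bound over a $\frac14$-net of size at most $9^{n^{k/2}}$ shows that $\|B\|\le C_1n^{k/4}$ with high probability, where $C_1$ depends only on $k$.

On this event, the choice $\lambda=1/(C_1n^{k/4})$ makes $\pE$ a pseudo-expectation of degree $k$. Since $f_\emptyset$ is a centered Gaussian of variance at most $n^k$, with high probability
\[
\val_{\cK_k}(\bW)\ge f_\emptyset+\lambda\sum_{|U|=k}|f_U|\ge cn^{3k/4}.
\]

Every entry of $s(x)$ is an average of monomials, so $\cK_k\subseteq[-1,1]^N$ with $N=n^k$. Thus \eqref{eq:fail} applies to $\cK_k$. As $\ip{\bW,s(y)}=o(n^{3k/4})$ with high probability, $\cK_k$ fails when $\sigma\ge Cn^{k/4}$.
\end{proof}

\end{document}
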